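\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cM}{{\cal M}}
\newcommand{\proof}{\noindent{\em Proof.} }
\newcommand{\fin}{\hfill $//$\medskip}

\title{Van Hove asymptotics for the Schr\"odinger operator of the
$H^{2|2}$ model via a weighted Nash inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a weighted Nash inequality for the random Schr\"odinger operator
associated with the $H^{2|2}$ model and the vertex-reinforced jump process on
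$\Z^d$, $d\geq 3$. We deduce that in the entire transient phase the heat kernel
decays like $t^{-d/2}$, the integrated density of states is asymptotic to
$cE^{d/2}$ as $E\to 0$, and dynamical localization fails at the bottom of the
spectrum. This answers questions of Disertori, Rapenne, Rojas-Molina and Zeng.
\end{abstract}

\section{Introduction}

In this paper we determine the behaviour, at the bottom of its spectrum, of the
random Schr\"odinger operator attached to the vertex-reinforced jump process
(VRJP) and to the supersymmetric $H^{2|2}$ sigma model. We do so by proving a
weighted Nash inequality and deriving from it sharp heat kernel estimates, which
are valid whenever the VRJP is transient.

Let $d\geq 3$ and $W>0$. The operator was introduced by Sabot, Tarr\`es and Zeng
\cite{STZ,SZ}. It acts on $\ell^2(\Z^d)$ by
\begin{equation}
Hu(x)=2\beta_xu(x)-W\sum_{y\sim x}u(y),
\label{eq:H}
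\end{equation}
where the law of the random field $\beta$ is given by
\begin{equation}
\E\, e^{-\sum_x\lambda_x\beta_x}=
\exp\Bigl\{-\sum_{\{x,y\}}W\bigl(\sqrt{(1+\lambda_x)(1+\lambda_y)}-1\bigr)\Bigr\}
\prod_x(1+\lambda_x)^{-1/2}
\label{eq:law}
\end{equation}
for finitely supported $\lambda\geq 0$; the sum on the right is over the edges of
$\Z^d$. Thus $H=-W\Delta+V$, where the potential $V=2\beta-2dW$ is stationary and
its restrictions to sets at distance at least two are independent. Large $W$
means weak disorder. Almost surely $H\geq 0$. We denote by $\mu_x$ the spectral
measure of $H$ at the site $x$ and by
\[ N(E)=\E\,\mu_0([0,E]) \]
the integrated density of states.

It follows from \cite{DS,DSZ,ST} and from a monotonicity theorem of Poudevigne
\cite{P} that there is a $W_c\in(0,\infty)$ such that the VRJP is recurrent for
$W<W_c$ and transient for $W>W_c$. Disertori, Rapenne, Rojas-Molina and Zeng
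\cite{DRRZ} proved that, as $E\to 0$,
\[ c|\log E|^{-d}\sqrt{E}\leq N(E)\leq C\sqrt{E}\quad\mbox{for small $W$},
\qquad N(E)\leq CE\quad\mbox{for large $W$}. \]
They obtained no lower bound at weak disorder, and no improvement of the upper
bound $C\sqrt E$ for intermediate $W$. Their Open question 1 asks for the exact
asymptotics of $N$ at weak disorder, and whether it approaches that of the
Laplacian. In Theorem \ref{thm:ids} we show that for {\em every} $W$ at which the
VRJP is transient
\begin{equation}
N(E)\sim\frac{1}{\Gamma(1+d/2)}\Bigl(\frac{E}{4\pi D}\Bigr)^{d/2},\qquad E\to 0.
\label{eq:i1}
\end{equation}
Here $D=D(W)\in(0,W]$ is an effective diffusion constant, and $D/W\to 1$ as
$W\to\infty$. For the free operator $-W\Delta$, (\ref{eq:i1}) is the classical
van Hove law, with $D=W$.

Open question 2 of \cite{DRRZ} asks whether the transition in the density of
states is unique and located at $W_c$. The authors point out that there might be
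an intermediate phase, in which the VRJP is transient but $N$ behaves differently
than at weak disorder. By Corollary \ref{cor:phase} there is no such phase, and
(\ref{eq:i1}) holds if and only if the VRJP is transient. We do not study the
exact order of $N$ inside the recurrent phase.

We also consider the unitary group $e^{-itH}$. For small $W$ the operator $H$ is
localized at all energies \cite{CZ}. Sabot and Zeng \cite{SZ} suggested that
transience of the VRJP should correspond to delocalization at the bottom of the
spectrum, and Open question 3 of \cite{DRRZ} asks whether dynamical localization
holds at the spectral edge for every $W$. The answer to the latter is negative.
By Theorem \ref{thm:trans}, in the transient phase we have almost surely, for all
$E_0>0$ and $q>d$,
\begin{equation}
\frac1T\int_0^T\sum_x|x|^q\bigl|\bigl(e^{-itH}1_{[0,E_0]}(H)\delta_0\bigr)(x)\bigr|^2dt
\geq c\,T^{(q-d)/2}
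\label{eq:i2}
\end{equation}
for large $T$, with a random $c>0$. This is a statement on transport and does not
determine the spectral type of $H$. (Absolutely continuous spectrum has recently
been obtained in \cite{O} for a different model, with small, independent and
uniformly distributed potentials.)

Both (\ref{eq:i1}) and (\ref{eq:i2}) are consequences of estimates on the heat
kernel $K(t,x,y)$ of $H$. In the transient phase the equation $H\psi=0$ has a
positive stationary solution \cite{SZ}. In Theorems \ref{thm:upper} and
\ref{thm:asym} we prove that
\begin{equation}
K(t,x,y)\leq X(x)X(y)\,t^{-d/2},\qquad
\lim_{t\to\infty}(4\pi Dt)^{d/2}K(t,x,y)=\frac{\psi(x)\psi(y)}{\E\,\psi(0)^2},
\label{eq:i3}
\end{equation}
where $X$ is a stationary field with finite moments of all orders.

To obtain (\ref{eq:i3}) we substitute $u=\psi f$. This removes the potential and
leaves a Markov generator with degenerate coefficients, for which we need a
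functional inequality with the Euclidean exponent. The transformation is
classical \cite{D}; for critical Hardy potentials it was combined with weighted
Sobolev inequalities by Barbatis, Filippas and Tertikas \cite{BFT}. In our case
the inequality reads (Theorem \ref{thm:nash})
\begin{equation}
\Bigl(\sum u^2\Bigr)^{1+2/d}\leq C\,\langle u,Hu\rangle
\Bigl(\sum\psi|u|\Bigr)^{2/d}\Bigl(\sum M^2\psi|u|\Bigr)^{2/d},
\label{eq:i4}
\end{equation}
where $M$ is a maximal function of $\psi^{2d}+\psi^{-2d}$. Nash inequalities with
a weight in the $L^1$ term were studied by Bakry, Bolley, Gentil and Maheux
\cite{BBGM}, and anchored Nash inequalities for random conductances by Mourrat
and Otto \cite{MO}. The weight in (\ref{eq:i4}) is stationary, so that it can be
controlled along the heat flow by the ergodic theorem. The limit in (\ref{eq:i3})
is identified by the local limit theorem of Andres and Taylor \cite{AT}.

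This scheme requires positive and negative moments of $\psi$. Berger, Legrand,
Poudevigne and Sabot \cite{BLPS} proved that all moments are finite when $d\geq4$
and $W$ is above the slab critical point, and conjectured the same for all
$d\geq 3$ and $W>W_c$. We prove this as an auxiliary result (Proposition
\ref{prop:mom}).

Section 2 is devoted to the moments of $\psi$, and Section 3 to the Nash
inequality. The heat kernel is estimated in Section 4. In Section 5 we turn to
the density of states and to quantum transport.

\section{Moments of the ground state}

In Section 2.1 we work on an arbitrary finite graph, and in Section 2.2 we return
to $\Z^d$. Of the results proved here, only Proposition \ref{prop:mom} is used
later.

\subsection{Finite graphs}

Let $S$ be a finite set. By {\em weights} on $S$ we mean a symmetric matrix
$a=(a_{xy})$ with nonnegative entries and zero diagonal, such that the pairs with
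$a_{xy}>0$ are the edges of a connected graph on $S$. Formula (\ref{eq:law}), with
$a_{xy}$ in place of $W$, defines a random field $\beta$ on $S$; we write $\E_a$
for the expectation. The matrix $H=2\beta-a$ is positive definite and $G=H^{-1}$
has positive entries \cite{STZ}. For $o\in S$ we set
\[ Z^o_x=G(o,x)/G(o,o). \]
Thus $Z^o_o=1$ and $HZ^o=0$ on $S\setminus\{o\}$.

The VRJP with weights $a$ is the process $Y$ that jumps from $x$ to $y$ at rate
$a_{xy}L_y(t)$, where $L_y(t)=1+\int_0^t1_{\{Y_s=y\}}ds$.

For $w>0$ we denote by $\xi_w$ an inverse Gaussian variable with density
$(w/2\pi z^3)^{1/2}\exp\{-w(z-1)^2/2z\}$, $z>0$. It has mean $1$ and variance
$1/w$, and for $s\geq0$, $F\geq 0$ and integers $p\geq 1$,
\begin{equation}
\begin{array}{c}
\E\, e^{-s\xi_w}=e^{w(1-\sqrt{1+2s/w})},\qquad
\E\,\xi_wF(\xi_w)=\E\, F(1/\xi_w),\\[2mm]
\E\,\xi_w^p\leq C_p(1+w^{1-p}).
\end{array}
\label{eq:ig}
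\end{equation}
With $r=\sqrt{1+2/w}$ the first formula gives
\[ \E|\xi_w-1|\geq \E\,e^{-\xi_w}-e^{-1}\geq\frac1e\cdot\frac{r-1}{r+1}
\geq\frac{1}{2e(w+2)}, \]
and therefore
\begin{equation}
e^{-w}\leq 11\,\E|\xi_w-1|.
\label{eq:ig2}
\end{equation}

We shall use the following known facts.

\medskip\noindent
(a) \cite[Theorem 2]{ST}, \cite[Theorem 3]{STZ}. If $Y_0=o$, then the limits
$U_x=\lim_{t\to\infty}L_x(t)/L_o(t)$ exist and $U$ has the law of $Z^o$. Given $U$,
the process $Y$ in the time scale $\sum_x(L_x(t)^2-1)$ is a Markov chain with
jump rates $a_{xy}U_y/(2U_x)$.

\medskip\noindent
(b) For $F\geq0$ there holds $\E_a[Z^o_xF(Z^o/Z^o_x)]=\E_aF(Z^x)$; in particular
$\E_aZ^o_x=1$. If the graph is a tree, then $Z^o_x$ is distributed as a product of
independent variables $\xi_{a_e}$, one for each edge $e$ of the path from $o$ to
$x$. Both statements are read off from the explicit density of $\log U$ in
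\cite[Theorem 2]{ST}.

\medskip\noindent
(c) Let $o\neq\delta$ and $S'=S\setminus\{o,\delta\}$, let $H'$ be the restriction
of $H$ to $S'$, and define the effective weight between $o$ and $\delta$ by
\[ w=a_{o\delta}+\sum_{x,y\in S'}a_{ox}(H')^{-1}(x,y)\,a_{y\delta}. \]
Given $\beta|_{S'}$, each of $Z^o_\delta$ and $Z^\delta_o$ has the law of $\xi_w$.
This is \cite[Lemma 5]{SZ}, which reduces the graph to a single edge of weight
$w$, combined with (b).

\medskip\noindent
(d) \cite[Theorem 6]{P}. If $a\leq a'$ entrywise, $c_x\geq0$, and $F\geq 0$ is
convex on $(0,\infty)$, then
\[ \E_{a'}F\Bigl(\sum_xc_xZ^o_x\Bigr)\leq\E_aF\Bigl(\sum_xc_xZ^o_x\Bigr). \]

\begin{lemma}
Suppose that $o$ and $x$ are joined by a path of at most $m$ edges, each of weight
at least $b>0$. Then $\E_a(Z^o_x)^p\leq(\E\,\xi_b^p)^m$ for all real
$p\notin(0,1)$.
\label{lem:path}
\end{lemma}
\proof We may assume that the path is self-avoiding and extend it to a spanning
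tree. We lower the weights to $b$ on the path and to $0$ off the tree. The result
follows from (d) and (b), since $\E\,\xi_b^p\geq1$. \fin

\begin{lemma}
Let $Y$ be the VRJP with weights $a$ started at $o$, let $(\cF_t)$ be its
filtration, and let $\tau$ be the hitting time of a vertex $\delta\neq o$. For
$\ell\geq 1$ set $\sigma=\inf\{t:L_o(t)>\ell\}$ and
$a'_{xy}=a_{xy}L_x(\sigma)L_y(\sigma)$. Then:

\noindent {\rm (i)} $\PP(L_o(\tau)>\ell)=\E_a\,e^{-(\ell-1)w}$.

\noindent {\rm (ii)} On the event $\{\sigma<\tau\}=\{L_o(\tau)>\ell\}$ there holds
\[ \PP(L_o(\tau)>2\ell\mid\cF_\sigma)=\E_{a'}\,e^{-w}. \]

\noindent {\rm (iii)} $\E\,(L_x(\sigma)/\ell)^{-p}\leq\E_a(Z^o_x)^{-p}$ for all
$x\in S$ and $p>0$.
\label{lem:vrjp}
\end{lemma}
\proof (i) We identify $U$ with $Z^o$. Then $2\beta_x=\sum_ya_{xy}U_y/U_x$ for
$x\neq o$, so $w$ is a function of $U$. Let $k$ solve $Hk=0$ on $S'$ with $k(o)=0$
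and $k(\delta)=1$, and note that $\sum_ya_{oy}k(y)=w$. The function
$h=U_\delta k/U$ is harmonic on $S'$ for the chain in (a), with $h(o)=0$ and
$h(\delta)=1$. Hence $h(y)$ is the probability that this chain, started at $y$,
reaches $\delta$ before $o$. The time that the chain spends at $o$ before hitting
$\delta$, which is $L_o(\tau)^2-1$, is therefore exponential with rate
\[ \frac12\sum_ya_{oy}U_yh(y)=\frac12\,wU_\delta . \]
By (c) and (\ref{eq:ig}),
\[ \PP(L_o(\tau)>\ell)=\E\,e^{-(\ell^2-1)wU_\delta/2}=\E_a\,e^{-(\ell-1)w}. \]

(ii) By (a) the time $\sigma$ is finite, and $Y_\sigma=o$. After $\sigma$ we set
$L'_x=L_x/L_x(\sigma)$ and we change time so that $L'_x$ grows at unit speed while
the process is at $x$. The jump rate from $x$ to $y$ becomes
$a_{xy}L_yL_x(\sigma)=a'_{xy}L'_y$. Hence, given $\cF_\sigma$, the new process is a
VRJP with weights $a'$ started at $o$. We apply to it part (i), with $2$ in place
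of $\ell$.

(iii) The limits $U'$ of the new process satisfy $U_x=U'_xL_x(\sigma)/\ell$, and
$\E[U'_x\mid\cF_\sigma]=1$ by (a) and (b). Thus
$L_x(\sigma)/\ell=\E[U_x\mid\cF_\sigma]$, and we conclude by Jensen's inequality.
\fin

\subsection{The lattice}

Let $\Lambda_n=[-n,n]^d\cap\Z^d$, and let $\psi_n$ be the solution of $H\psi_n=0$
in $\Lambda_n$ with $\psi_n=1$ outside $\Lambda_n$. We recall from
\cite[Theorems 1 and 2, Proposition 3]{SZ} that $\psi_n(x)$ is a positive
martingale of mean one with respect to the $\sigma$-fields generated by
$\beta|_{\Lambda_n}$. Its limit $\psi$ is a translation covariant function of
$\beta$ and satisfies $H\psi=0$. Either $\psi\equiv0$ almost surely and the VRJP is
recurrent, or $\psi>0$ everywhere almost surely and the VRJP is transient. In the
second case we say that {\em $W$ is transient}.

We identify all vertices outside $\Lambda_n$ to a single vertex $\delta$, adding
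the weights of parallel edges, and we denote by $a^{(n)}$ the resulting weights on
$S_n=\Lambda_n\cup\{\delta\}$. By (\ref{eq:law}) the law of $\beta|_{\Lambda_n}$ is
the same for $S_n$ as for $\Z^d$. Moreover $\psi_n=Z^\delta$ on $\Lambda_n$. From
now on $w$ is the effective weight between $0$ and $\delta$.

\begin{lemma}
Let $W$ be transient. Then $\E\,\psi(0)=1$. Moreover, for every $\epsilon>0$ there
exist $R$ and $b$ with the following property: if $n\geq R$, and if
$a\geq a^{(n)}$ are weights on $S_n$ that are at least $b$ on all lattice edges in
$\Lambda_R$, then
\[ \E_a|Z^\delta_0-1|\leq\epsilon . \]
\label{lem:glue}
\end{lemma}
\proof By (c) and (\ref{eq:ig}), for $x\in\Lambda_n$ and $s>0$,
\[ \E[\psi_n(x);\,\psi_n(x)>s]=\PP(\psi_n(x)<1/s). \]
Since $\inf_n\psi_n(x)>0$ almost surely, the right-hand side tends to zero as
$s\to\infty$, uniformly in $n$. So the martingale is uniformly integrable, a fact
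due to Rapenne \cite{R}. Hence $\E\,\psi(x)=1$ and $\psi_n(x)$ is the conditional
expectation of $\psi(x)$.

Let $A_R$ denote the average over $\Lambda_R$. By the ergodic theorem we can choose
$R$ with $\E|A_R\psi-1|\leq\epsilon/2$. By (d) and Jensen's inequality,
\[ \E_a|A_RZ^\delta-1|\leq\E|A_R\psi_n-1|\leq\epsilon/2 . \]
On the other hand, for $x\in\Lambda_R$, (b) and Lemma \ref{lem:path} with $p=2$ give
\[ \E_a|Z^\delta_0-Z^\delta_x|=\E_a|1-Z^0_x|\leq\bigl((1+1/b)^{dR}-1\bigr)^{1/2}, \]
which is at most $\epsilon/2$ if $b$ is large. We average over $x$ and add the two
estimates. \fin

The next proof is a stopping time iteration, in the spirit of the argument of Junk
\cite{J} that is used in \cite{BLPS} on the half-space. Here we stop the VRJP
itself instead of the martingale. Stopping only increases the weights, so no
comparison with a smaller graph is needed.

\begin{proposition}
{\rm (i)} If $W$ is transient, then $\E\,\psi(0)^p<\infty$ for every $p\in\R$.

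\noindent {\rm (ii)} For every $p\in\R$, $\E\,\psi(0)^p\to1$ as $W\to\infty$.
\label{prop:mom}
\end{proposition}
\proof (i) Fix an integer $p\geq2$, and let $R$ and $b$ be given by Lemma
\ref{lem:glue} for $\epsilon=2^{-p-1}/11$. Let $n\geq R$; the constants below do not
depend on $n$. We consider the VRJP on $S_n$ with weights $a^{(n)}$ started at $0$
and, in the notation of Lemma \ref{lem:vrjp}, we set
\[ F(\ell)=\PP(L_0(\tau)>\ell),\qquad
B=\{L_x(\sigma)\geq(b/W)^{1/2}\mbox{ for all }x\in\Lambda_R\}. \]
On the event $B$ the weights $a'$ satisfy the assumptions of Lemma \ref{lem:glue}.
Hence, by (c) and (\ref{eq:ig2}),
\[ \E_{a'}\,e^{-w}\leq 11\,\E_{a'}|Z^\delta_0-1|\leq2^{-p-1}\qquad\mbox{on }B. \]
By Markov's inequality, Lemma \ref{lem:vrjp} (iii) and Lemma \ref{lem:path},
\[ \PP(B^c)\leq|\Lambda_R|\,(b/W)^{p/2}\,(\E\,\xi_W^{-p})^{dR}\,\ell^{-p}=C\ell^{-p}. \]
Lemma \ref{lem:vrjp} (ii) now yields
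\[ F(2\ell)\leq2^{-p-1}F(\ell)+C\ell^{-p},\qquad\ell\geq1. \]
Thus the numbers $s_k=2^{kp}F(2^k)$ satisfy $s_{k+1}\leq s_k/2+2^pC$, and so they
are bounded. Since $F$ is nonincreasing, $F(\ell)\leq C\ell^{-p}$ for all
$\ell\geq1$. By Lemma \ref{lem:vrjp} (i),
\[ \E\,w^{1-p}=\frac{1}{\Gamma(p-1)}\int_0^\infty s^{p-2}F(1+s)\,ds\leq C, \]
and then (c) and (\ref{eq:ig}) give
\begin{equation}
\E\,\psi_n(0)^{1-p}=\E\,\psi_n(0)^p\leq C,\qquad n\geq R.
\label{eq:mom}
\end{equation}
As $p$ is arbitrary, (i) follows from Fatou's lemma.

(ii) Fix a transient $W_0$. By (d) and (\ref{eq:mom}), every positive or negative
moment of $\psi(0)$ is bounded uniformly for $W\geq W_0$. Given $\epsilon>0$, let
$b$ be given by Lemma \ref{lem:glue} for $W_0$. If $W\geq\max\{W_0,b\}$, the lemma
applies to the weights $a^{(n)}$ built from $W$ and shows that
$\E|\psi(0)-1|\leq\epsilon$. Hence $\psi(0)\to1$ in law, and all moments converge.
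\fin

\section{A weighted Nash inequality}

In this section and the next we assume that $W$ is transient. The letter $C$
denotes deterministic constants that depend only on $d$ and $W$. We set
\[ \theta(x)=\psi(x)^2,\qquad\omega_{xy}=W\psi(x)\psi(y),\qquad
\cE(f)=\sum_{\{x,y\}}\omega_{xy}(f(x)-f(y))^2 . \]
The equation $H\psi=0$ says that $2\beta_x\theta(x)=\sum_{y\sim x}\omega_{xy}$.
Therefore
\begin{equation}
\langle\psi f,H\psi f\rangle=\cE(f)
\label{eq:gs}
\end{equation}
for every finitely supported real function $f$. We also define
\[ M(x)=\sup_{\ell\geq1}\ \ell^{-d}\sum_{|y-x|_\infty\leq\ell}
\bigl(\psi(y)^{2d}+\psi(y)^{-2d}\bigr). \]
The field $M$ is stationary and $M\geq 2$. By Proposition \ref{prop:mom} and Wiener's
maximal ergodic theorem \cite{K}, $M(0)$ has finite moments of all orders.

Let $Q\subset\Z^d$ be a cube of side $\ell$, that is, with $\ell^d$ points. We write
$\theta(Q)=\sum_Q\theta$, and $\cE_Q$ for the part of $\cE$ that comes from the edges
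in $Q$. We shall use the Sobolev--Poincar\'e inequality
\begin{equation}
\Bigl(\sum_Q|f-\bar f|^{\frac{2d}{d-1}}\Bigr)^{\frac{d-1}{d}}\leq
C_0\Bigl(\sum_{\{x,y\}\subset Q}|f(x)-f(y)|^{\frac{2d}{d+1}}\Bigr)^{\frac{d+1}{d}},
\label{eq:sp}
\end{equation}
where $\bar f$ is the mean of $f$ on $Q$ and $C_0$ depends only on $d$. It follows
from the corresponding inequality on Euclidean cubes by multilinear interpolation
of $f$. We set
\[ P(Q)=C_0\Bigl(\sum_Q\theta^d\Bigr)^{1/d}
\Bigl(\sum_{\{x,y\}\subset Q}\omega_{xy}^{-d}\Bigr)^{1/d}, \]
so that $P(Q)=0$ when $Q$ is a single point.

\begin{lemma}
For every cube $Q$ of side $\ell$ and every real function $f$ there holds
\begin{equation}
\sum_Q\theta f^2\leq P(Q)\,\cE_Q(f)+\frac{1}{\theta(Q)}\Bigl(\sum_Q\theta|f|\Bigr)^2 .
\label{eq:cube}
\end{equation}
Moreover, for every $x\in Q$,
\begin{equation}
P(Q)\leq C\ell^2M(x)^{2/d},\qquad\theta(Q)^{-1}\leq\ell^{-d}M(x).
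\label{eq:cube2}
\end{equation}
\label{lem:cube}
\end{lemma}
\proof We have
\[ \sum_Q\theta f^2-\frac{1}{\theta(Q)}\Bigl(\sum_Q\theta f\Bigr)^2
=\min_{c\in\R}\sum_Q\theta(f-c)^2
\leq\Bigl(\sum_Q\theta^d\Bigr)^{\frac1d}
\Bigl(\sum_Q|f-\bar f|^{\frac{2d}{d-1}}\Bigr)^{\frac{d-1}{d}} . \]
By H\"older's inequality the right-hand side of (\ref{eq:sp}) is at most
$C_0(\sum\omega_{xy}^{-d})^{1/d}\cE_Q(f)$, and (\ref{eq:cube}) follows. For $x\in Q$
both $\sum_Q\theta^d$ and $\sum_Q\theta^{-d}$ are at most $\ell^dM(x)$. Since
$2W^d\omega_{yz}^{-d}\leq\theta(y)^{-d}+\theta(z)^{-d}$, this gives the bound on
$P(Q)$. Finally, by Jensen's inequality,
$\ell^d/\theta(Q)\leq(\ell^{-d}\sum_Q\theta^{-d})^{1/d}\leq M(x)$. \fin

\begin{theorem}
For every $T>0$ and every real function $f$ on $\Z^d$ there holds
\begin{equation}
\sum\theta f^2\leq T\,\cE(f)+CT^{-d/2}\Bigl(\sum\theta|f|\Bigr)
\Bigl(\sum\theta M^2|f|\Bigr).
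\label{eq:nash}
\end{equation}
\label{thm:nash}
\end{theorem}
\proof Call a dyadic cube $Q\subset\Z^d$ of side $\ell$ admissible if it is a single
point, or if $\ell^2\leq T$ and $P(Q)\leq T$. The maximal admissible cubes form a
partition of $\Z^d$, and $P(Q)\leq T$ for each of them.

Let $Q$ be a cube of this partition and let $x\in Q$. The dyadic parent of $Q$ is
not admissible. Hence either $4\ell^2>T$ or, by (\ref{eq:cube2}) applied to the
parent, $4C\ell^2M(x)^{2/d}>T$. In both cases $\ell^{-d}\leq CT^{-d/2}M(x)$. Using
(\ref{eq:cube2}) again we obtain
\[ \theta(Q)^{-1}\leq CT^{-d/2}M(x)^2,\qquad x\in Q. \]
So the last term of (\ref{eq:cube}) is at most
\[ CT^{-d/2}\Bigl(\sum_{\Z^d}\theta|f|\Bigr)\sum_Q\theta M^2|f|, \]
and (\ref{eq:nash}) follows by summing (\ref{eq:cube}) over the partition. \fin

\noindent{\bf Remark.} For finitely supported $u=\psi f$, optimizing over $T$ and
using (\ref{eq:gs}) gives (\ref{eq:i4}).

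\section{Heat kernel estimates}

We now apply Theorem \ref{thm:nash} to the heat kernel
$K(t,x,y)=\langle\delta_x,e^{-tH}\delta_y\rangle$. Since $H$ is a bounded
perturbation of a multiplication operator, the finitely supported functions form a
core for it. The map $f\mapsto\psi f$ is unitary from $\ell^2(\Z^d,\theta)$ onto
$\ell^2(\Z^d)$ and preserves this core. By (\ref{eq:gs}) it transforms $H$ into the
operator $H_\psi$ associated with the closure of $\cE$ on the finitely supported
functions. Hence $e^{-tH_\psi}$ is the semigroup of the minimal Markov chain with
jump rates $\omega_{xy}/\theta(x)$; see \cite{KL}. Its kernel $K_\psi$ with respect
to $\theta$ is symmetric and nonnegative, and
\begin{equation}
K(t,x,y)=\psi(x)\psi(y)K_\psi(t,x,y),\qquad\sum_y\theta(y)K_\psi(t,x,y)\leq1 .
\label{eq:rel}
\end{equation}

\begin{theorem}
{\bf (upper bound)} Let $W$ be transient and set
\[ X(x)=\sup_{t>0}\ t^{d/4}K(t,x,x)^{1/2}. \]
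Then $X$ is a stationary ergodic field, $\E\,X(0)^r<\infty$ for all $r>0$, and
\begin{equation}
K(t,x,y)\leq X(x)X(y)\,t^{-d/2},\qquad t>0,\quad x,y\in\Z^d.
\label{eq:upper}
\end{equation}
\label{thm:upper}
\end{theorem}
\proof The field $X$ is a translation covariant function of $\beta$, and
(\ref{eq:upper}) follows from $K(t,x,y)^2\leq K(t,x,x)K(t,y,y)$. It remains to
estimate the moments. Let
\[ f_t=K_\psi(t,0,\cdot),\qquad h(t)=\sum\theta f_t^2=K_\psi(2t,0,0),\qquad
g(t)=\sum\theta M^2f_t . \]
Then $h'(t)=-2\cE(f_t)$ and $\sum\theta f_t\leq1$. Inequality (\ref{eq:nash}) with
$T=2t/d$ gives
\[ h(t)\leq-\frac td\,h'(t)+Ct^{-d/2}g(t), \]
that is, $(t^dh)'\leq Ct^{d/2-1}g$. Since $h\leq1/\theta(0)$, we may integrate from
zero and obtain
\begin{equation}
t^{d/2}h(t)\leq Ct^{-d/2}\int_0^ts^{d/2-1}g(s)\,ds\leq\frac Ct\int_0^tg(s)\,ds .
\label{eq:ode}
\end{equation}

The last expression is an ergodic average. For a function $\varphi$ of the
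potential define
\[ (\Pi_t\varphi)(\beta)=\sum_x\theta(x)K_\psi(t,0,x)\,\varphi(\beta_{x+\cdot}). \]
The operators $\Pi_t$ are positive, form a semigroup, and are contractions on
$L^\infty$. Let $\QQ$ be the finite measure $\theta(0)\,d\PP$. By stationarity and
the symmetry of $K_\psi$ we have, for $\varphi\geq0$,
\[ \int\Pi_t\varphi\,d\QQ=\E\Bigl[\theta(0)\,\varphi\sum_x\theta(-x)K_\psi(t,0,-x)\Bigr]
\leq\int\varphi\,d\QQ . \]
So $\Pi_t$ is a contraction on $L^r(\QQ)$ for every $r\in[1,\infty]$. Now
$g(s)=\Pi_s(M(0)^2)$, and hence $\varphi=\int_0^1g(s)\,ds$ lies in $L^r(\QQ)$ for all
$r<\infty$. For $t\geq1$,
\[ \frac1t\int_0^tg(s)\,ds\leq2\varphi^*,\qquad\mbox{where}\quad
\varphi^*=\sup_{k\geq1}\frac1k\sum_{j=0}^{k-1}\Pi_1^j\varphi . \]
By the Hopf--Dunford--Schwartz maximal inequality \cite{K}, $\varphi^*\in L^r(\QQ)$
for all $1<r<\infty$. The same is then true under $\PP$, because
\[ \E\,(\varphi^*)^r\leq\bigl(\E\,\theta(0)^{-1}\bigr)^{1/2}
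\Bigl(\int(\varphi^*)^{2r}d\QQ\Bigr)^{1/2}. \]
We use (\ref{eq:rel}) and (\ref{eq:ode}) to bound $K(t,0,0)$ for $t\geq2$, and the
bound $K(t,0,0)\leq1$ for $t\leq2$. This gives
$X(0)^2\leq C(1+\theta(0)\varphi^*)$, which has finite moments of all orders. \fin

To identify the limit we use the following result of Andres and Taylor
\cite[Theorems 1.2 and 1.5]{AT}, which we state under stronger moment assumptions
than theirs. Let $\omega$ be stationary ergodic positive conductances on $\Z^d$ and
let $\theta$ be a positive, translation covariant function of $\omega$. Suppose that
$\omega_{xy}^{\pm1}$ and $\theta(x)^{\pm1}$ have finite moments of all orders. Let
$p$ be the kernel, with respect to $\theta$, of the chain with rates
$\omega_{xy}/\theta(x)$. Then there is a deterministic positive definite matrix
$\Sigma^2$ such that almost surely
\begin{equation}
n^dp(n^2s,0,\lfloor nz\rfloor)\longrightarrow\frac{k_s(z)}{\E\,\theta(0)},
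\qquad n\to\infty,
\label{eq:llt}
\end{equation}
locally uniformly in $(s,z)\in(0,\infty)\times\R^d$. Here $k_s$ is the centred
Gaussian density with covariance $s\Sigma^2$. Moreover $\E[\theta(0)]\,\Sigma^2$ is the
limiting covariance of the chain with rates $\omega_{xy}$ \cite[Remark 1.3]{AT}. It
is therefore given by the usual variational formula \cite{DFGW},
\begin{equation}
\E[\theta(0)]\ v\cdot\Sigma^2v=\inf_\varphi\ \E\sum_{y\sim0}\omega_{0y}
\bigl(v\cdot y+\varphi(\omega_{y+\cdot})-\varphi(\omega)\bigr)^2,
\label{eq:var}
\end{equation}
the infimum being over bounded measurable $\varphi$.

\begin{theorem}
{\bf (large time asymptotics)} Let $W$ be transient. There exists a constant
$D=D(W)$, with
\begin{equation}
\frac{W}{\E\,\psi(0)^2\ \E\,\psi(0)^{-2}}\leq D\leq W,
\label{eq:D}
\end{equation}
such that for all $x,y\in\Z^d$
\begin{equation}
\lim_{t\to\infty}(4\pi Dt)^{d/2}K(t,x,y)=\frac{\psi(x)\psi(y)}{\E\,\psi(0)^2},
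\label{eq:asym}
\end{equation}
almost surely and in $L^r(\PP)$ for every $r<\infty$. Moreover $D/W\to1$ as
$W\to\infty$.
\label{thm:asym}
\end{theorem}
\proof We check the assumptions for (\ref{eq:llt}). Our conductances are a covariant
function of the finitely dependent field $\beta$, so they are ergodic, and the
moment conditions hold by Proposition \ref{prop:mom}. To see that $\theta$ is a
function of $\omega$, note that $\psi(y)/\psi(z)=\omega_{xy}/\omega_{xz}$ if $y$ and
$z$ are neighbours of $x$. Hence $\omega$ determines $\psi(y)/\psi(0)$ for all
$y\in2\Z^d$. Since $\beta$ is also ergodic under $2\Z^d$, the averages of these ratios
over $2\Z^d\cap\Lambda_n$ converge to $1/\psi(0)$.

The law of $\omega$ is invariant under the symmetries of the lattice, so that
$\Sigma^2=2D\,{\rm Id}$ for some $D>0$. We apply (\ref{eq:llt}) with
$n=\lfloor\sqrt t\rfloor$, $s=t/n^2$ and $z=y/n$. Together with (\ref{eq:rel}) this
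gives the almost sure limit (\ref{eq:asym}) for $x=0$, and by stationarity for all
$x$. Convergence in $L^r(\PP)$ follows by dominated convergence from Theorem
\ref{thm:upper}.

Let $v=e$ be a coordinate vector in (\ref{eq:var}). The choice $\varphi=0$ gives an
upper bound. For a lower bound we keep only the terms $y=\pm e$ and use the
Cauchy--Schwarz inequality, noting that the increments of $\varphi$ have mean zero.
We obtain
\[ \bigl(\E\,\omega_{0e}^{-1}\bigr)^{-1}\leq D\,\E\,\psi(0)^2\leq\E\,\omega_{0e}. \]
Since $\E\,(\psi(0)\psi(e))^{\pm1}\leq\E\,\psi(0)^{\pm2}$, this implies (\ref{eq:D}).
The last assertion follows from (\ref{eq:D}) and Proposition \ref{prop:mom} (ii).
\fin

\section{Density of states and transport}

We finally translate the estimates of Section 4 into information on the spectral
measures and on the unitary group.

\subsection{The density of states}

\begin{theorem}
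{\bf (van Hove asymptotics)} Let $d\geq3$, let $W$ be transient, and let $D$ be as
in Theorem \ref{thm:asym}. Then
\begin{equation}
\lim_{E\downarrow0}\frac{N(E)}{E^{d/2}}=\frac{1}{(4\pi D)^{d/2}\,\Gamma(1+d/2)},
\label{eq:ids}
\end{equation}
and almost surely, for every $x\in\Z^d$,
\begin{equation}
\lim_{E\downarrow0}\frac{\mu_x([0,E])}{N(E)}=\frac{\psi(x)^2}{\E\,\psi(0)^2}.
\label{eq:loc}
\end{equation}
If $N_0$ is the integrated density of states of $-W\Delta$, then
\[ \lim_{W\to\infty}\ \lim_{E\downarrow0}\frac{N(E)}{N_0(E)}=1 . \]
\label{thm:ids}
\end{theorem}
\proof The Laplace transforms of $dN$ and $\mu_x$ are $\E\,K(t,0,0)$ and $K(t,x,x)$.
By the convergence in $L^1(\PP)$ in Theorem \ref{thm:asym},
\[ \int_{[0,\infty)}e^{-tE}dN(E)\sim(4\pi Dt)^{-d/2},\qquad t\to\infty, \]
and (\ref{eq:ids}) follows from Karamata's Tauberian theorem
\cite[Section XIII.5]{F}. In the same way the almost sure convergence gives
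(\ref{eq:loc}). The function $N_0$ satisfies (\ref{eq:ids}) with $W$ in place of $D$.
So the inner limit in the last assertion is $(W/D)^{d/2}$, which tends to one. \fin

\begin{corollary}
Let $d\geq3$ and $W>0$. The following are equivalent:

\noindent {\rm (i)} the VRJP is transient;

\noindent {\rm (ii)} $E^{-d/2}N(E)$ has a finite positive limit as $E\downarrow0$;

\noindent {\rm (iii)} $N(E)=O(E^{1+\epsilon})$ as $E\downarrow0$, for some
$\epsilon>0$;

\noindent {\rm (iv)} $\int_{[0,\infty)}E^{-1}dN(E)<\infty$.
\label{cor:phase}
\end{corollary}
\proof By Theorem \ref{thm:ids}, (i) implies (ii). Clearly (ii) implies (iii), and
(iii) implies (iv). By monotone convergence the integral in (iv) is the expectation
of $\lim_{\eta\downarrow0}(H+\eta)^{-1}(0,0)$. According to
\cite[Theorems 1 (ii) and 2 (ii)]{SZ} this expectation is finite if and only if the
martingale $\psi_n(0)$ is bounded in $L^2$. In that case $\E\,\psi(0)=1$, and the VRJP
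is transient. \fin

\subsection{Quantum transport}

For a bounded Borel function $\chi$ and $q>0$ we set
\[ \cM_{q,\chi}(t)=\sum_x|x|^q\bigl|\bigl(e^{-itH}\chi(H)\delta_0\bigr)(x)\bigr|^2
\in[0,\infty]. \]
Dynamical localization in an interval $I$ requires that $\cM_{q,1_I}$ be almost surely
bounded in time for every $q$. The next proof follows the idea of Guarneri \cite{G}
of comparing the total mass of a wave packet with the mass that it can have in a
ball. As for the one-dimensional polymer models of \cite{JSS}, only a shrinking
neighbourhood of one special energy is used.

\begin{theorem}
{\bf (transport at the spectral edge)} Let $d\geq3$ and let $W$ be transient. Almost
surely, for every $q>0$ and every bounded Borel function $\chi$ that equals one on
some interval $[0,E_0]$, $E_0>0$, there holds
\[ \liminf_{T\to\infty}\ T^{-(q-d)/2}\cdot\frac1T\int_0^T\cM_{q,\chi}(t)\,dt>0 . \]
In particular, $H$ is not dynamically localized in any interval $[0,E_0]$.
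\label{thm:trans}
\end{theorem}
\proof Fix a probability density $\rho\in C_c^\infty(0,1)$ and let
$F(\lambda)=\int_0^1e^{-i\lambda s}\rho(s)\,ds$. Then $|F|\geq\cos1>1/2$ on $[0,1]$, and
$|F(\lambda)|\leq C(1+\lambda)^{-d}$ for $\lambda\geq0$; in this proof $C$ may also
depend on $\rho$ and $\chi$. We consider the vector
\begin{equation}
v_T=F(TH)\chi(H)\delta_0=\int_0^1\rho(s)\,e^{-iTsH}\chi(H)\delta_0\,ds .
\label{eq:v}
\end{equation}
By Theorem \ref{thm:ids} there is a random $c>0$ such that, for all large $T$,
\begin{equation}
\|v_T\|^2\geq\frac14\,\mu_0([0,1/T])\geq2c\,T^{-d/2}.
\label{eq:mass}
\end{equation}
On the other hand, Theorem \ref{thm:upper} gives
\[ \int|F(T\lambda)|\,d\mu_x(\lambda)\leq C\int_0^\infty s^{d-1}e^{-s}K(sT,x,x)\,ds
\leq CX(x)^2T^{-d/2}. \]
Hence, by the spectral theorem and the Cauchy--Schwarz inequality,
\[ |v_T(x)|\leq CX(0)X(x)\,T^{-d/2},\qquad x\in\Z^d. \]
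By the ergodic theorem, for every $\kappa>0$ and all large $T$,
\[ \sum_{|x|\leq\kappa\sqrt T}|v_T(x)|^2\leq CX(0)^2\,\E[X(0)^2]\,\kappa^d\,T^{-d/2}. \]
We choose $\kappa$, depending on the realization, so that the right-hand side is at
most $cT^{-d/2}$. In view of (\ref{eq:mass}),
\[ \sum_x|x|^q|v_T(x)|^2\geq c\,\kappa^q\,T^{(q-d)/2} \]
for all large $T$. By (\ref{eq:v}) and Jensen's inequality the left-hand side is at
most $\|\rho\|_\infty T^{-1}\int_0^T\cM_{q,\chi}(t)\,dt$. This proves the lower bound,
and the last assertion follows by taking $q>d$. \fin

\end{document}
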